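\documentclass[a4paper,11pt]{article}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand*{\C}{\mathbb{C}}
\newcommand*{\R}{\mathbb{R}}
\newcommand*{\Z}{\mathbb{Z}}
\newcommand*{\E}{\mathbb{E}}
\newcommand*{\DD}{\mathbb{D}}
\newcommand*{\eps}{\varepsilon}
\DeclareMathOperator{\artanh}{artanh}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}
\newtheorem{question}{Question}

\title{The free energy expansion of the open exclusion process converges at all densities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The large deviation functional of the steady state of the boundary driven symmetric exclusion process is known explicitly in dimension one. In higher dimensions it has been studied through formal expansions. We prove that these expansions converge, with no smallness assumption. For every bounded Lipschitz domain we express the pressure as an explicit series that converges geometrically for every bounded field. We then show that the expansion of the large deviation functional around a suitable equilibrium converges for all reservoir densities strictly between zero and one, uniformly over all density profiles. The proofs rest on a zero-free polydisc for the generating polynomial of the steady state, which holds on every finite graph.
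\end{abstract}

\section{Introduction}
The large deviation functional of the density plays the role of a free energy for steady states out of equilibrium. There are two ways to compute it. A few one-dimensional models can be solved exactly, as Derrida, Lebowitz and Speer~\cite{DLS} did for the symmetric exclusion process. In general one has the macroscopic fluctuation theory of Bertini, De Sole, Gabrielli, Jona-Lasinio and Landim~\cite{BDGJL02}. It describes the functional by a variational problem over space-time trajectories, which is then treated by perturbation theory.

We work with the basic model of the subject.

\begin{example}[The open exclusion process]\label{ex:model}
Let $D\subset\R^d$ be a bounded Lipschitz domain and let $m:\R^d\to[-1,1]$ be a Lipschitz function. Let $\Lambda_N=\{x\in\Z^d\mid x/N\in D\}$ and let $\partial\Lambda_N$ be the set of its outside neighbours. A configuration is a vector $\sigma\in\{-1,1\}^{\Lambda_N}$, where $1$ stands for a particle and $-1$ for a hole. Every edge of $\Z^d$ that meets $\Lambda_N$ rings at rate one. If an edge inside $\Lambda_N$ rings, the values at its ends are exchanged. If an edge $xy$ with $y\in\partial\Lambda_N$ rings, then $\sigma_x$ is replaced by an independent sign with mean $m(y/N)$. Thus the reservoirs have density $(1+m)/2$. We denote the unique stationary measure by $\mu_N$.

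Let $\sigma^N$ be the function on $D$ that equals $\sigma_x$ on the cell $Q_x=(x+[0,1)^d)/N$ for $x\in\Lambda_N$, and is zero elsewhere. It lies in the set of \emph{profiles}
\[
\mathcal M=\{s\in L^\infty(D;\R)\mid \|s\|\le1\},
\]
which we equip with the weak$^*$ topology. Here and below $\|\cdot\|$ is the supremum norm. The \emph{free energy} $V$ is the rate function in the large deviation principle $\mu_N(\sigma^N\approx s)\approx\exp(-N^dV(s))$. The \emph{pressure} of a field $h\in L^\infty(D;\R)$ is
\begin{equation}\label{eq:pressure}
P(h)=\lim_{N\to\infty}N^{-d}\log\E_{\mu_N}\exp\Big(N^d\int_Dh\sigma^N\Big).
\end{equation}
Put $J(s)=\frac{1+s}2\log(1+s)+\frac{1-s}2\log(1-s)$. For $D=(0,1)$ and $m(0)\ne m(1)$, the formula of~\cite{DLS} reads
\begin{equation}\label{eq:DLS}
V(s)=\sup_\varphi\int_0^1\Big(J(s)-s\artanh\varphi-\tfrac12\log(1-\varphi^2)+\log\frac{\varphi'}{m(1)-m(0)}\Big),
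\end{equation}
where $\varphi$ ranges over the monotone functions that agree with $m$ at $0$ and $1$.
\end{example}

For $d\ge2$ no closed formula like~\eqref{eq:DLS} is known. An expansion of the pressure in the field was proposed in~\cite{BDGJL02}. Expansions of the free energy in the strength of the drive were developed by Sasa~\cite{Sasa}, by Bodineau and Derrida~\cite{BD}, and by Saha and Sadhu~\cite{SS}. These works compute the first terms formally. They leave open whether the series converge, and in particular whether they determine the functional far from equilibrium. There is reason for caution, since in related models a strong drive makes the free energy non-differentiable. This is called a \emph{Lagrangian phase transition}~\cite{BDGJL10}.

We settle the convergence problem for the model of Example~\ref{ex:model}, in every dimension and arbitrarily far from equilibrium. Throughout, $\theta\in(0,1]$ denotes an upper bound on $|m|$.

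\subsection{The pressure}
Let $\rho$ be the harmonic function on $D$ with $\rho-m\in H^1_0(D)$, and let $(S_t)_{t\ge0}$ be the heat semigroup on $D$ with Dirichlet boundary conditions. For a functional $F$ on $L^\infty(D;\C)$ we write $F'(a)$ for the function on $D$, if there is one, that satisfies $\frac{d}{dz}F(a+zv)|_{z=0}=\int_DF'(a)v$ for all bounded $v$. We define $F_1(a)=\int_D\rho a$ and, for $k\ge2$,
\begin{equation}\label{eq:recursion}
F_k(a)=-\sum_{i=1}^{k-1}\int_0^\infty\!\!\int_D(\nabla S_ta)^2\,F_i'(S_ta)\,F_{k-i}'(S_ta)\,dx\,dt .
\end{equation}
Here $(\nabla b)^2=\sum_j(\partial_jb)^2$. We will see that each $F_k$ is a homogeneous polynomial of degree $k$ and that $F_k'(a)$ is a bounded function, so the recursion makes sense.

\begin{theorem}\label{thm:pressure}
For every $h\in L^\infty(D;\R)$ the limit~\eqref{eq:pressure} exists, and
\begin{equation}\label{eq:series}
P(h)=\int_D\log\cosh h+\sum_{k\ge1}F_k(\tanh h),
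\qquad\text{where}\quad |F_k(a)|\le\frac{|D|\,(\theta\|a\|)^k}{k}.
\end{equation}
Under $\mu_N$, the profile $\sigma^N$ satisfies the large deviation principle on $\mathcal M$ with speed $N^d$ and rate function $V(s)=\sup_h\big(\int_Dhs-P(h)\big)$.
\end{theorem}

The Taylor series of $P$ in $h$ has a finite radius of convergence even in equilibrium. The theorem says that passing to the variable $\tanh h$ makes it converge for all bounded fields. This includes the case where some reservoirs are full and others are empty. If $\theta<1$, the rate of convergence is independent of $h$. We prove Theorem~\ref{thm:pressure} in Section~\ref{sec:limit}.

As an illustration, integration by parts gives
\[
F_2(a)=-\frac12\int_D\rho^2a^2-\int_0^\infty\!\!\int_D(\nabla\rho)^2(S_ta)^2\,dx\,dt .
\]
The last term describes the long range correlations found by Spohn~\cite{Spohn}.

\subsection{The free energy}
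To expand around equilibrium, fix a constant $m_0\in(-1,1)$ and a nonzero bounded Lipschitz function $g:\R^d\to\R$. Let $V_\eps$ be the free energy for the reservoirs $m=m_0+\eps g$. The next result is proved in Section~\ref{sec:free}.

\begin{theorem}\label{thm:free}
Let $\eps_*=(1-|m_0|)/\|g\|$. There are functionals $W_j:\mathcal M\to\R$ such that, for all real $\eps$ with $|\eps|<\eps_*$ and all $s\in\mathcal M$,
\begin{equation}\label{eq:drive}
V_\eps(s)=\int_DJ(s)+\sum_{j\ge0}\eps^jW_j(s).
\end{equation}
For every $\eps_1\in(0,\eps_*)$ there is a constant $C$ such that $\sup_{s\in\mathcal M}|W_j(s)|\le C\eps_1^{-j}$ for all $j$. Moreover, $s\mapsto V_\eps(s)-\int_DJ(s)$ extends holomorphically to a neighbourhood of $\mathcal M$ in $L^\infty(D;\C)$.
\end{theorem}

This covers all reservoir densities that stay away from $0$ and $1$. Given a nonconstant $m$ with $\|m\|<1$, let $m_0$ be the midpoint of its range and let $g=m-m_0$. Then $|m_0|+\|g\|=\|m\|$, so $\eps_*\ge1/\|m\|>1$ and we may take $\eps=1$. As a bound valid for all $g$, the radius $\eps_*$ is optimal: for a constant $g$ of the appropriate sign, $V_\eps$ blows up as $\eps\to\eps_*$.

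The last assertion shows that $V$ is real analytic at every profile with $\|s\|<1$. Hence no Lagrangian phase transition occurs at these profiles, however strong the drive.

\subsection{Arbitrary graphs}
The process of Example~\ref{ex:model} can be run on any finite graph whose vertices are divided into a set $\Lambda$ of sites and a set $\partial\Lambda$ of reservoirs, with a mean $m_y$ for each $y\in\partial\Lambda$. We assume that every edge meets $\Lambda$ and that every site is connected to a reservoir by a path. We encode the stationary measure $\mu$ by the polynomial
\begin{equation}\label{eq:Z}
Z(a)=\E_\mu\prod_{x\in\Lambda}(1+a_x\sigma_x),\qquad a\in\C^\Lambda .
\end{equation}
Its coefficients are polynomials in the $m_y$, so $Z$ is also defined for complex reservoirs.

\begin{theorem}\label{thm:zeros}
If $m_y\in\C$ and $|m_y|\le\theta$ for all $y\in\partial\Lambda$, then $Z(a)\neq0$ whenever $\theta\|a\|<1$. The part $L_k$ of degree $k$ in the Taylor series of $\log Z$ satisfies $|L_k(a)|\le|\Lambda|(\theta\|a\|)^k/k$.
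\end{theorem}

Since $\mu(\sigma)=2^{-|\Lambda|}Z(\sigma)$, for $\theta<1$ the steady state has the form $\mu(\sigma)=2^{-|\Lambda|}\exp\sum_kL_k(\sigma)$. So it is a Gibbs measure whose energy per site is given by a geometrically convergent series, uniformly in the graph.

\subsection{Related work}
In dimension one, the functional~\eqref{eq:DLS} was identified with the dynamical quasi-potential in~\cite{BDGJL03}. Bodineau and Giacomin~\cite{BG} derived the stationary large deviation principle directly from the dynamical one. Farfan~\cite{Farfan} extended their result to the cylinder $(-1,1)\times\mathbb T^{d-1}$, using the dynamical principle of~\cite{FLM}. In that geometry the large deviation principle is therefore known. So is the convexity of its rate function, because the dynamical action of this model is convex. Our contribution is the convergent expansions, and our proofs do not use dynamical large deviations.

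Theorem~\ref{thm:zeros} is a short extension of the theorem of Borcea, Br\"and\'en and Liggett~\cite{BBL} that symmetric exclusion preserves absence of zeros in a half-plane. Liggett~\cite{Liggett} applied that theorem to stationary measures. We use a disc adapted to the reservoirs instead of a half-plane.

Deducing analyticity of a limit from absence of zeros goes back to Yang and Lee~\cite{YL}, and the estimate on $L_k$ is the standard one from Barvinok's method~\cite{Barvinok}. Our passage from absence of zeros to bounded ratios, and then to Cauchy estimates on their Taylor coefficients, follows Regts~\cite{Regts}. Chen, Liu and Vigoda~\cite{CLV} used multivariate zero-freeness to bound sums of influences, as we do in Lemma~\ref{lem:bounds}.

\subsection{Overview of proof}
Theorem~\ref{thm:zeros} bounds the ratios $u_x=\partial_xZ/Z$ and their derivatives independently of the graph. These bounds serve two purposes. First, they make the Taylor series of $N^{-d}\log Z$ converge uniformly in $N$, so that we can take the limit term by term. Second, they yield local equilibrium. Stationarity is an exact differential equation for $Z$. Differentiating it once shows that $u_x$ varies slowly in $x$, and differentiating it twice shows that neighbouring sites decorrelate. With these two facts the equation closes in the limit and becomes~\eqref{eq:recursion}. Finally, we invert the Legendre transform by a fixed point argument. The bound on the ratios says precisely that the relevant holomorphic map sends a ball strictly into itself.

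Section~\ref{sec:tools} collects some tools. Section~\ref{sec:graphs} treats finite graphs, Section~\ref{sec:limit} the scaling limit and Section~\ref{sec:free} the free energy. We end with two questions.

\section{Tools}\label{sec:tools}
\subsection{Conventions}
We write $\DD_r=\{z\in\C\mid|z|<r\}$. If $f$ is holomorphic near $0\in\C^\Lambda$, then $f^{(k)}$ denotes its homogeneous part of degree $k$. For any $a$ and sufficiently small $r$,
\begin{equation}\label{eq:part}
f^{(k)}(a)=\frac1{2\pi i}\oint_{|z|=r}f(za)\frac{dz}{z^{k+1}} .
\end{equation}
Vectors in $\C^\Lambda$ are extended by zero unless we say otherwise. We orient the edges arbitrarily and put $\nabla_ef=f_x-f_y$ for $e=xy$. For $x\in\Lambda$ we put $\Delta f(x)=\sum_{y\sim x}(f_y-f_x)$.

\subsection{Complex analysis}
\begin{lemma}\label{lem:cauchy}
Let $f$ be holomorphic on $\DD_{r+\delta}^\Lambda$ with $|f|\le M$, and let $\|a\|\le r$. Then the $j$-th derivative of $f$ satisfies
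\[
|\mathrm{d}^jf(a)[v_1,\dots,v_j]|\le M(j/\delta)^j\|v_1\|\cdots\|v_j\| .
\]
In particular $\sum_y|\partial_yf(a)|\le M/\delta$.
\end{lemma}
\begin{proof}
Apply Cauchy's estimate to $f(a+z_1v_1+\dots+z_jv_j)$ on the polydisc $|z_i|<\delta/(j\|v_i\|)$. For the last claim take $j=1$ and choose the phases of the entries of $v_1$.
\end{proof}

The next lemma is the disc version of~\cite[Theorem 4.20]{BBL}. We recall the argument.

\begin{lemma}\label{lem:swap}
Let $p(z,w)$ be affine in each variable and nonzero on $\DD_r^2$, and let $\lambda\in[0,1]$. Then $(1-\lambda)p(z,w)+\lambda p(w,z)$ is nonzero on $\DD_r^2$.
\end{lemma}
\begin{proof}
Fix $z\neq w$. We must show that $p(w,z)/p(z,w)$ is not a negative real number. Applying one M\"obius map to both variables and clearing denominators does not change this ratio. So we may replace $\DD_r$ by the upper half-plane and assume that $w-z$ is real and positive. Write
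\[
\frac{p(w,z)}{p(z,w)}=\frac{p(w,w)}{p(z,w)}\cdot\frac{p(w,z)}{p(w,w)} .
\]
The first factor is $1$ or of the form $(w-\zeta)/(z-\zeta)$ with $\Im\zeta\le0$, so its argument lies in $(-\pi,0]$. In the same way the argument of the second factor lies in $[0,\pi)$.
\end{proof}

We also need the fixed point theorem of Earle and Hamilton~\cite{EH}, in the following form.

\begin{theorem}[Earle--Hamilton]\label{thm:EH}
Let $T$ be a holomorphic map from the open ball of radius $\tau$ around $0$ in a complex Banach space into the concentric closed ball of radius $\tau'<\tau$. Then $T$ has a unique fixed point. The iterates $T^n(0)$ converge to it geometrically, with constants that depend only on $\tau$ and $\tau'$.
\end{theorem}

\subsection{The discrete heat equation}
We identify a function on $\Lambda_N$ with the step function on $\R^d$ that is constant on the cells $Q_x$. A function $a\in L^\infty(D;\C)$ is extended by zero and discretized as $a^N_x=N^d\int_{Q_x}a$ for $x\in\Lambda_N$. Then $\|a^N\|\le\|a\|$ and $a^N\to a$ in $L^1$. We put
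\[
\mathcal E_N(f)=N^{2-d}\sum_e|\nabla_ef|^2,
\]
where the sum is over the edges that meet $\Lambda_N$. Let $\rho^N$ be the function that satisfies $\Delta\rho^N=0$ on $\Lambda_N$ and equals $m(y/N)$ at $y\in\partial\Lambda_N$. The following facts are standard. They also hold for complex $m$.

\begin{lemma}\label{lem:heat}
\begin{itemize}
\item[(i)] Suppose that $f^N$ vanishes outside $\Lambda_N$ and that $\mathcal E_N(f^N)$ is bounded. Then a subsequence converges in $L^2$ to some $f\in H^1_0(D)$, and its difference quotients converge weakly to $\nabla f$.
\item[(ii)] The energies $\mathcal E_N(\rho^N)$ are bounded, and $\rho^N\to\rho$ in $L^2(D)$.
\item[(iii)] Let $a\in C_c^\infty(D)$ and $b^N_t=e^{tN^2\Delta}a^N$. There are constants $C,c>0$ such that
\[
\|b_t^N\|\le\|a\|,\qquad\|\Delta b^N_t\|\le CN^{-2},\qquad\mathcal E_N(b^N_t)\le Ce^{-ct}.
\]
For each $t$, the functions $b_t^N$ and their difference quotients converge in $L^2$ to $S_ta$ and $\nabla S_ta$.
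\end{itemize}
\end{lemma}
\begin{proof}
In (i), the discrete Poincar\'e inequality and the Kolmogorov--Riesz criterion give a subsequential limit in $H^1(\R^d)$ that vanishes outside $\overline D$. It belongs to $H_0^1(D)$ because $D$ is Lipschitz.

For (ii), Dirichlet's principle bounds $\mathcal E_N(\rho^N)$ by $\mathcal E_N(m(\cdot/N))$. Apply (i) to $\rho^N-m(\cdot/N)$. Every limit of $\rho^N$ is weakly harmonic and hence equals $\rho$.

The bounds in (iii) follow from the maximum principle and the Poincar\'e inequality, since $\Delta$ commutes with its semigroup. By (i) and the Arzel\`a--Ascoli theorem, $t\mapsto b_t^N$ has subsequential limits. Each is an $H^1_0(D)$-valued solution of the heat equation, so it equals $S_ta$. The bounded functions $N^2\Delta b^N_t$ converge weakly on $D$ to the Laplacian of $S_ta$. Summation by parts now gives $\mathcal E_N(b^N_t)\to\int_D|\nabla S_ta|^2$, so the weak convergence of the difference quotients is strong.
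\end{proof}

\subsection{Large deviations}
We use the following version of the G\"artner--Ellis theorem~\cite[Corollary 4.6.14]{DZ}.

\begin{theorem}\label{thm:GE}
Let $X_N$ be random elements of a fixed compact subset of a real locally convex Hausdorff space. Suppose that $P(h)=\lim_NN^{-d}\log\E\, e^{N^d\langle h,X_N\rangle}$ exists, is finite and is Gateaux differentiable on the dual space. Then $X_N$ satisfies the large deviation principle with speed $N^d$, and the rate function is the Legendre transform of $P$.
\end{theorem}

\section{The steady state on a finite graph}\label{sec:graphs}
\subsection{A zero-free polydisc}
We first describe the dynamics on polynomials that are affine in each $a_x$. For an edge $e=xy$ inside $\Lambda$, let $T_e$ exchange the variables $a_x$ and $a_y$. For an edge $e=xy$ with $y\in\partial\Lambda$, let
\[
T_ep=(1+m_ya_x)\,p|_{a_x=0}.
\]
When $e$ rings, the generating polynomial $p$ of the law of $\sigma$ becomes $T_ep$. So with $\mathcal L=\sum_e(T_e-I)$, stationarity reads $\mathcal LZ=0$.

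\begin{lemma}\label{lem:unique}
For any complex $(m_y)$ there is a unique such polynomial $Z$ with $\mathcal LZ=0$ and $Z(0)=1$. Its part of degree $k$ is homogeneous of degree $k$ in $(m_y)$, and $e^{t\mathcal L}1\to Z$ as $t\to\infty$.
\end{lemma}
\begin{proof}
Write $\mathcal L=\mathcal L_0+\mathcal L_1$. Here $\mathcal L_0$ preserves degrees and does not depend on $m$, while $\mathcal L_1$ raises degrees by one and is linear in $m$. In the basis of monomials, each edge contributes a symmetric negative semidefinite matrix to $\mathcal L_0$. An element of the kernel of $\mathcal L_0$ is therefore invariant under all exchanges, and does not depend on $a_x$ for any $x$ adjacent to a reservoir. By our connectivity assumption it is constant. So $\mathcal L_0$ is negative definite in each degree $k\ge1$, and $Z$ is determined by $Z^{(k)}=-\mathcal L_0^{-1}\mathcal L_1Z^{(k-1)}$. On polynomials without constant term, $\mathcal L$ is block triangular with negative eigenvalues. Hence $e^{t\mathcal L}(1-Z)\to0$.
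\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:zeros}]
Let $\mathcal K$ be the set of polynomials that are affine in each variable, have constant term $1$ and are nonzero on $\DD_{1/\theta}^\Lambda$. By Hurwitz's theorem $\mathcal K$ is closed.

We claim that $(1-\lambda)I+\lambda T_e$ preserves $\mathcal K$ for $\lambda\in[0,1]$. For an edge inside $\Lambda$ this is Lemma~\ref{lem:swap}. For $e=xy$ with $y\in\partial\Lambda$, introduce a new variable $a_y$. If $p\in\mathcal K$, then $(1+m_ya_y)p$ is nonzero when all variables lie in $\DD_{1/\theta}$. Apply Lemma~\ref{lem:swap} to the pair $a_x,a_y$ and then set $a_y=0$. The result is $(1-\lambda)p+\lambda T_ep$, which proves the claim.

Since $T_e^2$ is $I$ or $T_e$, each operator $e^{t(T_e-I)}$ with $t\ge0$ has this form. By the Lie product formula $e^{t\mathcal L}$ preserves $\mathcal K$, and Lemma~\ref{lem:unique} gives $Z\in\mathcal K$.

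Finally, write $Z(za)=\prod_i(1-\beta_iz)$. There are at most $|\Lambda|$ factors, and $|\beta_i|\le\theta\|a\|$ by what we just proved. The bound follows from $L_k(a)=-\frac1k\sum_i\beta_i^k$.
\end{proof}

\subsection{Bounds on the ratios}
For $\theta\|a\|<1$ and $x,y\in\Lambda$ we define
\[
u_x=\frac{\partial_xZ}{Z},\qquad c_{xy}=\partial_x\partial_y\log Z .
\]
Note that $c_{xx}=-u_x^2$ and $u_x^{(k-1)}=\partial_xL_k$. For $y\in\partial\Lambda$ we set $u_y=m_y$, and we set $c_{xy}=0$ unless both $x$ and $y$ lie in $\Lambda$. For every edge $e=xy$ we put
\[
w_e=u_xu_y+c_{xy}.
\]
For edges inside $\Lambda$ this equals $\partial_x\partial_yZ/Z$.

\begin{lemma}\label{lem:bounds}
The following bounds hold, with constants that do not depend on the graph.
\begin{itemize}
\item[(i)] If $\theta\|a\|<1$, then $|u_x|\le\theta|1-a_xu_x|$ and $|u_x|\le\theta/(1-\theta\|a\|)$.
\item[(ii)] If $\theta\|a\|\le1/2$, then $u_x$, $w_e$ and their first two derivatives in directions of supremum norm at most one are bounded by a constant $C=C(\theta)$. Also $\sum_y|c_{xy}|\le C$.
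\item[(iii)] For $k\ge1$ and all $a$ we have $|u_x^{(k-1)}(a)|\le3k\theta^k\|a\|^{k-1}$. If $\|a\|,\|a'\|\le r$, then
\[
\sum_x|u_x^{(k-1)}(a)-u_x^{(k-1)}(a')|\le C(k,r,\theta)\sum_x|a_x-a'_x| .
\]
\end{itemize}
\end{lemma}
\begin{proof}
Write $Z=(1+a_x\varphi_x)Z|_{a_x=0}$, where $\varphi_x$ does not depend on $a_x$. By Theorem~\ref{thm:zeros} this is nonzero for all $|a_x|<1/\theta$, so $|\varphi_x|\le\theta$. Now (i) follows from $u_x=\varphi_x/(1+a_x\varphi_x)$.

By (i) and Lemma~\ref{lem:cauchy}, the sum $\sum_y|c_{xy}|$ is bounded for $\theta\|a\|\le3/4$, and hence so is $w_e$. A second application of Lemma~\ref{lem:cauchy} gives (ii).

The first bound in (iii) is clear for $k=1$. For $k\ge2$ use~\eqref{eq:part} and (i) on the circle $\theta\|za\|=1-1/k$. Since $c_{xy}$ is symmetric, (ii) gives $\sum_x|\partial_yu_x|\le C$. So $u$ is Lipschitz for the $\ell^1$-norm on the convex set $\theta\|a\|\le1/2$, and the second bound follows from~\eqref{eq:part}.
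\end{proof}

\subsection{An exact equation}
In the next lemma $(\rho_x)$ denotes the harmonic extension of $(m_y)$ to $\Lambda$.

\begin{lemma}\label{lem:exact}
If $\theta\|a\|<1$, then
\begin{equation}\label{eq:exact}
\sum_{x\in\Lambda}(u_x(a)-\rho_x)\,\Delta a(x)=\sum_e(\nabla_ea)^2\,w_e(a).
\end{equation}
Consequently $L_1(a)=\sum_x\rho_xa_x$, and for $k\ge2$ and all $a\in\C^\Lambda$,
\begin{equation}\label{eq:discrete recursion}
L_k(a)=-\int_0^\infty\sum_e(\nabla_ee^{t\Delta}a)^2\,w_e^{(k-2)}(e^{t\Delta}a)\,dt .
\end{equation}
\end{lemma}
\begin{proof}
We claim that for every edge $e=xy$,
\begin{equation}\label{eq:edge}
\frac{T_eZ-Z}{Z}=-\nabla_ea\,\nabla_eu-(\nabla_ea)^2w_e .
\end{equation}
If $e$ lies inside $\Lambda$, write $Z=A+Ba_x+B'a_y+Ka_xa_y$. Then $T_eZ-Z=(a_x-a_y)(B'-B)$ and $B'-B=\partial_yZ-\partial_xZ-(a_x-a_y)K$, which gives~\eqref{eq:edge}. If $y\in\partial\Lambda$, then
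\[
T_eZ-Z=(1+m_ya_x)(Z-a_x\partial_xZ)-Z=a_x(m_yZ-\partial_xZ)-a_x^2m_y\partial_xZ .
\]
This is again~\eqref{eq:edge}, because $a_y=0$ and $u_y=m_y$.

The left sides of~\eqref{eq:edge} sum to zero. As $\rho$ is harmonic, $\sum_e\nabla_ea\nabla_e\rho=0$, so in the sum we may replace $u$ by $u-\rho$. This function vanishes on $\partial\Lambda$, and summation by parts gives~\eqref{eq:exact}.

The vectors $a_t=e^{t\Delta}a$ satisfy $\|a_t\|\le\|a\|$ and tend to zero exponentially. The left side of~\eqref{eq:exact} at $a_t$ is the time derivative of $\log Z(a_t)-\sum_x\rho_xa_t(x)$. Integrating over $t$ and comparing homogeneous parts proves the remaining claims.
\end{proof}

\section{The scaling limit}\label{sec:limit}
In this section we prove Theorem~\ref{thm:pressure}. We apply Section~\ref{sec:graphs} to $\Lambda_N$. For later use we allow $m$ to be a complex Lipschitz function with $|m|\le\theta$.

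\subsection{Bounded ratios give local equilibrium}
Equation~\eqref{eq:discrete recursion} does not yet determine $L_k$ from lower order terms, because $w_e^{(k-2)}$ contains $c_{xy}^{(k-2)}=\partial_x\partial_yL_k$. The next lemma removes this term. It also supplies the compactness needed to take limits of products.

\begin{lemma}\label{lem:local}
Let $b=b^N\in\C^{\Lambda_N}$ satisfy $\theta\|b\|\le1/2$ and $\|\Delta b\|=O(N^{-2})$. Evaluate $u$ and $c$ at $b$. Then
\begin{itemize}
\item[(i)] the energies $\mathcal E_N(u)$ are bounded;
\item[(ii)] for every $\psi\in C_c^\infty(D)$ and $z\in\Z^d\setminus\{0\}$,
\[
\gamma_N(z):=N^{-d}\sum_x\psi(x/N)\,c_{x,x+z}\longrightarrow0 .
\]
\end{itemize}
\end{lemma}
\begin{proof}
Summation by parts gives $\sum_e|\nabla_eb|^2=O(N^{d-2})$, and therefore $\sum_e|\nabla_eb|=O(N^{d-1})$.

For (i) we differentiate~\eqref{eq:exact} at $b$ in a direction $v$:
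\[
\sum_x(u_x-\rho^N_x)\Delta v(x)+\sum_x\mathrm du_x[v]\,\Delta b(x)
=2\sum_e\nabla_eb\,\nabla_ev\,w_e+\sum_e(\nabla_eb)^2\,\mathrm dw_e[v].
\]
Take $v=\overline{u(b)-\rho^N}$, which is bounded. The first sum is then $-N^{d-2}\mathcal E_N(v)$. Estimating the other three by Lemma~\ref{lem:bounds}(ii) and the Cauchy--Schwarz inequality gives $\mathcal E_N(v)\le C+C\mathcal E_N(v)^{1/2}$. Together with Lemma~\ref{lem:heat}(ii) this proves (i).

For (ii) we differentiate~\eqref{eq:exact} twice, in bounded directions $v$ and $v'$. By Lemma~\ref{lem:bounds}(ii), the terms that still contain a factor $\Delta b$ or $\nabla_eb$ add up to $O(N^{d-1})$. The remaining terms give
\begin{equation}\label{eq:second}
\sum_{x,y}c_{xy}\big(\Delta v(x)\,v'_y+v_x\,\Delta v'(y)\big)-2\sum_ew_e\nabla_ev\,\nabla_ev'=O(N^{d-1}),
\end{equation}
uniformly over such directions. Write the left side as $\sum_{x,y}B_{xy}v_xv'_y$. Using $c_{xx}=-u_x^2$ and $w_{xy}=u_xu_y+c_{xy}$, we find for $x\ne y$ that
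\[
B_{xy}=\sum_{\substack{x'\sim x\\x'\ne y}}(c_{x'y}-c_{xy})+\sum_{\substack{y'\sim y\\y'\ne x}}(c_{xy'}-c_{xy})-\mathbf 1_{x\sim y}(u_x-u_y)^2 .
\]
Let $(\xi_x)_{x\in\Z^d}$ be independent uniform signs. On $\Lambda_N$ take $v_x=\psi(x/N)\xi_x$ and $v'_y=\xi_{y-z}$. Averaging~\eqref{eq:second} over the signs yields
\[
\sum_x\psi(x/N)B_{x,x+z}=O(N^{d-1}).
\]
By (i), the terms $(u_x-u_y)^2$ contribute $O(N^{d-2})$ to this sum. Shifting the argument of $\psi$ by one lattice step costs $O(N^{d-1})$. Hence, for each fixed $z\neq0$,
\[
\sum_{z'\sim z,\ z'\ne0}\big(\gamma_N(z')-\gamma_N(z)\big)=O(1/N).
\]
Lemma~\ref{lem:bounds}(ii) also shows that $\sum_z|\gamma_N(z)|$ is bounded. So every pointwise subsequential limit $\gamma$ of $\gamma_N$ is harmonic on the graph $\Z^d\setminus\{0\}$ and tends to zero at infinity. All components of this graph are infinite. The maximum principle, applied to the real and imaginary parts, gives $\gamma=0$.
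\end{proof}

\subsection{Convergence of the coefficients}
\begin{lemma}\label{lem:coefficients}
For each $k\ge1$, the functional $F_k$ is a well-defined bounded homogeneous polynomial of degree $k$ on $L^\infty(D;\C)$. It satisfies $\|F_k'(a)\|\le3k\theta^k\|a\|^{k-1}$, and $F_k'$ is Lipschitz for the $L^1$-norm on bounded subsets of $L^\infty$. If $f^N\in\C^{\Lambda_N}$ are uniformly bounded and converge to $a$ in $L^1$, then
\[
N^{-d}L_k(f^N)\to F_k(a)\qquad\text{and}\qquad u^{(k-1)}(f^N)\to F_k'(a)\ \text{ weakly}^*\text{ in }L^\infty(D).
\]
\end{lemma}
\begin{proof}
We begin with a reduction. Suppose that $N^{-d}L_k(a^N)$ converges for all $a\in C_c^\infty(D)$. By the first bound in Lemma~\ref{lem:bounds}(iii), the functionals $N^{-d}L_k$ are Lipschitz for the $L^1$-norm on bounded sets, uniformly in $N$. So $N^{-d}L_k(f^N)$ converges for every sequence as in the statement, and the limit $G(a)$ depends only on $a$. As a limit of uniformly bounded homogeneous polynomials of degree $k$, the functional $G$ is such a polynomial too.

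Now let $v\in L^\infty(D;\C)$. The polynomials $z\mapsto N^{-d}L_k(f^N+zv^N)$ have degree at most $k$ and converge pointwise, so their derivatives at $0$ converge. These derivatives are $\int_Du^{(k-1)}(f^N)v$. Hence $u^{(k-1)}(f^N)$ converges weakly$^*$ to $G'(a)$, which inherits both bounds of Lemma~\ref{lem:bounds}(iii). It thus suffices to prove convergence for smooth $a$ and to identify $G$ with $F_k$.

We use induction on $k$. The case $k=1$ follows from Lemmas~\ref{lem:exact} and~\ref{lem:heat}(ii). Let $k\ge2$ and $a\in C_c^\infty(D)$, and let $b_t^N$ be as in Lemma~\ref{lem:heat}(iii). After a change of time,~\eqref{eq:discrete recursion} becomes
\begin{equation}\label{eq:scaled}
N^{-d}L_k(a^N)=-\int_0^\infty N^{-d}\sum_{e=xy}(N\nabla_eb_t^N)^2\Big(\sum_{i=1}^{k-1}u_x^{(i-1)}u_y^{(k-i-1)}+c_{xy}^{(k-2)}\Big)dt,
\end{equation}
where the bracket is evaluated at $b_t^N$.

Fix $t$. By induction, $u^{(i-1)}(b^N_t)\to F_i'(S_ta)$ weakly$^*$ for $i<k$. This convergence also holds in $L^2(D)$. For $i=1$ that is Lemma~\ref{lem:heat}(ii). For $i\ge2$, apply Lemma~\ref{lem:local}(i) to $\zeta b_t^N$ with $\zeta$ on a small circle, and use~\eqref{eq:part}. This shows that $u^{(i-1)}(b_t^N)$ has bounded energy. It vanishes on $\partial\Lambda_N$, so Lemma~\ref{lem:heat}(i) applies. In the same way, Lemma~\ref{lem:local}(ii), formula~\eqref{eq:part} and dominated convergence show that the bounded function $x\mapsto c^{(k-2)}_{x,x+z}(b_t^N)$ tends to zero weakly$^*$, for each unit vector $z$.

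Consider the edges in the $j$-th coordinate direction. By the previous paragraph, the bracket in~\eqref{eq:scaled} is bounded and converges weakly$^*$ on $D$ to $\sum_iF_i'(S_ta)F'_{k-i}(S_ta)$. By Lemma~\ref{lem:heat}(iii), the factor $(N\nabla_eb^N_t)^2$ converges in $L^1$ to $(\partial_jS_ta)^2$. So the integrand in~\eqref{eq:scaled} converges for each $t$. It is bounded by $Ce^{-ct}$, and therefore $N^{-d}L_k(a^N)$ converges to the right side of~\eqref{eq:recursion}.

It remains to identify $G(a)$ for general $a$. Choose uniformly bounded $a_n\in C_c^\infty(D)$ that converge to $a$ in $L^2$. Then
\[
\int_0^\infty\!\!\int_D|\nabla S_t(a_n-a)|^2\,dx\,dt=\frac12\int_D|a_n-a|^2\to0 .
\]
By induction, the functions $F_i'(S_ta_n)$ with $i<k$ are uniformly bounded and converge in $L^1$ to $F_i'(S_ta)$. So the right side of~\eqref{eq:recursion} is defined at $a$ and is continuous along this sequence, as is $G$. Hence $G=F_k$.
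\end{proof}

For $\theta\|a\|<1$ we can now define the holomorphic maps
\[
F(a)=\sum_{k\ge1}F_k(a),\qquad U(a)=F'(a)=\sum_{k\ge1}F_k'(a).
\]

\begin{proof}[Proof of Theorem~\ref{thm:pressure}]
Since $N^{-d}|\Lambda_N|\to|D|$, the bound on $F_k$ follows from Theorem~\ref{thm:zeros} and Lemma~\ref{lem:coefficients}. For $\sigma=\pm1$ we have $e^{h\sigma}=\cosh h\,(1+\sigma\tanh h)$, so
\[
N^{-d}\log\E_{\mu_N}\exp\Big(N^d\int_Dh\sigma^N\Big)=N^{-d}\sum_x\log\cosh h^N_x+\sum_{k\ge1}N^{-d}L_k(\tanh h^N).
\]
The functions $\tanh h^N$ converge in $L^1$ to $\tanh h$ and are bounded by $\tanh\|h\|<1$. Each term converges by Lemma~\ref{lem:coefficients}, and Theorem~\ref{thm:zeros} dominates the series by a geometric one. This proves~\eqref{eq:series}. In particular $P$ is differentiable, with
\begin{equation}\label{eq:gradient}
P'(h)=a+(1-a^2)U(a),\qquad a=\tanh h .
\end{equation}
Give $L^\infty(D;\R)$ the topology induced by integration against bounded functions. On the compact set $\mathcal M$ this is the weak$^*$ topology. Theorem~\ref{thm:GE} now gives the large deviation principle.
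\end{proof}

\section{From the pressure to the free energy}\label{sec:free}
To prove Theorem~\ref{thm:free} we have to solve the equation $P'(h)=s$, also for complex reservoirs. The following lemma makes this possible.

\begin{lemma}\label{lem:cavity}
Let $m$ be a complex Lipschitz function with $|m|\le\theta$. Then
\[
\Phi(a)=\frac{U(a)}{1-aU(a)}
\]
defines a holomorphic map from $\{a\in L^\infty(D;\C)\mid\theta\|a\|<1\}$ to $L^\infty(D;\C)$, and $\|\Phi(a)\|\le\theta$.
\end{lemma}
\begin{proof}
By Lemmas~\ref{lem:coefficients} and~\ref{lem:bounds}(iii), the functions $u=u(a^N)$ converge weakly$^*$ to $U=U(a)$. The first inequality of Lemma~\ref{lem:bounds}(i) can be written as
\[
(1-\theta^2|a^N|^2)\,|u|^2+2\theta^2\,\Re(a^Nu)\le\theta^2 .
\]
Integrate it over a measurable subset of $D$. Replacing $a^N$ by $a$ changes the integral by $o(1)$. The resulting functional of $u$ is convex and continuous on $L^2$, hence weakly lower semicontinuous. It follows that $|U|\le\theta|1-aU|$ almost everywhere. Then $1\le|1-aU|+|aU|\le2|1-aU|$, so $1-aU$ is invertible in $L^\infty$, and both claims follow.
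\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:free}]
Fix $\eps_1\in(0,\eps_*)$ and put $\theta=|m_0|+\eps_1\|g\|<1$. For $\eps\in\DD_{\eps_1}$, let $F_\eps$ and $\Phi_\eps$ denote the maps $F$ and $\Phi$ for the reservoirs $m_0+\eps g$. By Lemmas~\ref{lem:unique} and~\ref{lem:coefficients}, $F_k$ and $F_k'$ are polynomials in $\eps$ of degree at most $k$, and the bounds on them hold uniformly in $\eps$. So $F_\eps(a)$ and $\Phi_\eps(a)$ are jointly holomorphic for $|\eps|<\eps_1$ and $\|a\|<1/\theta$.

Choose $\tau\in(\theta,1)$ and $r\in(1,1/\theta)$, and define
\[
A(s,\varphi)=\frac{s-\varphi}{1-s\varphi}.
\]
For a real number $s\in[-1,1]$ and a complex number $\varphi$ with $|\varphi|\le\tau$ we have
\[
|1-s\varphi|^2-|s-\varphi|^2=(1-s^2)(1-|\varphi|^2)\ge0,
\]
and so $|A(s,\varphi)|\le1$. By compactness there is $\delta>0$ with $(1+\delta)\tau<1$ such that $|A(s,\varphi)|\le r$ whenever $|\varphi|\le\tau$ and $s\in\C$ is within distance $\delta$ of $[-1,1]$. Let $\Omega$ be the open $\delta$-neighbourhood of $\mathcal M$ in $L^\infty(D;\C)$.

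For $(s,\eps)\in\Omega\times\DD_{\eps_1}$ consider the map
\[
\varphi\longmapsto\Phi_\eps(A(s,\varphi)).
\]
By Lemma~\ref{lem:cavity} it sends the open ball of radius $\tau$ in $L^\infty(D;\C)$ holomorphically into the closed ball of radius $\theta$. Theorem~\ref{thm:EH} gives a unique fixed point $\varphi=\varphi(s,\eps)$. It is a uniform limit of iterates started at $0$. Hence it is holomorphic in $(s,\eps)$, and it is real when $s$ and $\eps$ are real. It follows that
\begin{equation}\label{eq:W}
W(s,\eps)=\int_D\Big(\tfrac12\log(1-\varphi^2)-s\artanh\varphi-\log(1-s\varphi)\Big)-F_\eps(A(s,\varphi))
\end{equation}
is a bounded holomorphic function on $\Omega\times\DD_{\eps_1}$.

We claim that $V_\eps(s)=\int_DJ(s)+W(s,\eps)$ for real $\eps$ and $s\in\mathcal M$. Suppose first that $\|s\|<1$. Put $a=A(s,\varphi)$ and
\[
h=\artanh a=\artanh s-\artanh\varphi,
\]
which is a bounded function. The fixed point equation says that $U(a)=\varphi/(1+a\varphi)$. So~\eqref{eq:gradient} gives
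\[
P'(h)=\frac{a+\varphi}{1+a\varphi}=s .
\]
Since $P$ is convex, $V_\eps(s)=\int_Dhs-P(h)$. The claim now follows from~\eqref{eq:series} and the identities
\begin{align*}
\log\cosh h&=-\tfrac12\log(1-s^2)-\tfrac12\log(1-\varphi^2)+\log(1-s\varphi),\\
J(s)&=s\artanh s+\tfrac12\log(1-s^2).
\end{align*}
For general $s\in\mathcal M$, note that $V_\eps$ is convex, lower semicontinuous and finite at $0$. Hence $V_\eps(s)=\lim_{t\uparrow1}V_\eps(ts)$. Both $\int_DJ(ts)$ and $W(ts,\eps)$ are continuous at $t=1$, which proves the claim.

Expanding $W(s,\eps)$ in $\eps$ gives~\eqref{eq:drive}, and Cauchy's estimate gives $|W_j(s)|\le C\eps_1^{-j}$ uniformly in $s$. By the claim, the coefficients $W_j$ do not depend on the choice of $\eps_1$. The function $W(\cdot,\eps)$ is the required holomorphic extension.
\end{proof}

\section{Concluding remarks}
We have obtained a convergent series for the pressure, not a closed formula. Given that series, the free energy of any profile is computed by a geometrically convergent iteration followed by~\eqref{eq:W}. The fixed point $\varphi$ takes the place of the optimizer in~\eqref{eq:DLS}. In both cases $V'(s)=\artanh s-\artanh\varphi$.

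Our bounds depend on Lemma~\ref{lem:swap}, which is special to symmetric exchanges. The formal expansions of~\cite{BDGJL02,BD} apply to general diffusive systems, and the phase transitions of~\cite{BDGJL10} show that global regularity needs some hypothesis.

\begin{question}
Consider a boundary driven diffusive system with constant diffusivity and a concave analytic mobility. Does the expansion of its free energy around a suitable equilibrium converge for all reservoir densities?
\end{question}

When full and empty reservoirs are both present, Theorem~\ref{thm:pressure} still applies. In Theorem~\ref{thm:free}, however, the physical value of $\eps$ then lies on the circle $|\eps|=\eps_*$.

\begin{question}
Let $m_0=0$, and suppose that $\|g\|=1$ and that $g$ takes both values $1$ and $-1$ on $\partial D$. For which profiles $s$ does the series~\eqref{eq:drive} converge at $\eps=1$?
\end{question}

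\end{document}
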